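\documentclass[10pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cat}{\operatorname{CAT}(0)}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}

\title[Boundary actions in arbitrary rank]{Boundary actions of CAT(0) spaces in arbitrary rank:\\ topological freeness and $C^\ast$-selflessness}
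\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a nontrivial group $G$ act properly on a $\cat$ space $X$ of bounded geometry. We prove that if $C^\ast_r(G)$ is simple, then it is completely selfless. No rank-one element, cocompactness, geodesic completeness or finite generation is assumed. We deduce that a nontrivial subgroup of a $\cat$ group is $C^\ast$-selfless exactly when its amenable radical is trivial. When $G$ has trivial amenable radical and no fixed point at infinity, we find inside the visual boundary of $X$ a topologically free $G$-boundary whose reduced crossed product is simple and purely infinite. These results carry theorems of Ma, Wang and Yang from rank one to arbitrary rank.
\end{abstract}
\maketitle

\section{Introduction}
A countable group $G$ is \emph{$C^\ast$-simple} if $C^\ast_r(G)$ is simple. Kalantar and Kennedy \cite{KK} showed that this happens exactly when $G$ has a topologically free boundary, in the following sense.

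\begin{defn}
A compact $G$-space is a \emph{$G$-boundary} if it is minimal and the orbit closure of every probability measure on it contains a Dirac mass. It is \emph{topologically free} if the points with trivial stabilizer are dense.
\end{defn}

Following Robert \cite{Ro}, a nontrivial group $G$ is \emph{$C^\ast$-selfless} if the diagonal embedding of $A=C^\ast_r(G)$ in a norm ultrapower extends to a trace-preserving embedding of the reduced free product $A\ast A$. This implies simplicity, stable rank one and strict comparison \cite[Theorem 3.1]{Ro}. Ozawa \cite{Oz} introduced a strengthening, \emph{complete} selflessness, which is stable under minimal tensor products. Whether every $C^\ast$-simple group is $C^\ast$-selfless is an open problem \cite[Problem XCI]{STW}.

Ma, Wang and Yang \cite[Theorems A and D]{MWY} considered a proper action of a non-elementary group $G$, without nontrivial finite normal subgroups, on a proper $\cat$ space $X$. They assumed that $G$ contains a rank-one element, and that the action is cocompact or $X$ is geodesically complete. They proved that the limit set $\Lambda G$ is a topologically free \emph{strong} boundary: any proper closed subset can be moved into any nonempty open set. Selflessness of $C^\ast_r(G)$ and pure infiniteness of $C(\Lambda G)\rtimes_rG$ then follow from \cite{Oz} and \cite{LS}.

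The purpose of this paper is to dispense with the rank-one element.

\subsection{Topologically free boundary actions in arbitrary rank}
Without a rank-one element, the limit set need not be minimal, as a product of two trees shows. A topologically free strong boundary need not exist either: a group having one satisfies no nontrivial mixed identity \cite{Oz}, which excludes $\mathbb F_2\times\mathbb F_2$. We therefore look for a $G$-boundary inside the visual boundary $\del X$.

\begin{defn}\label{def:bg}
A complete $\cat$ space has \emph{bounded geometry} if for all $R,r>0$ there is $P(R,r)<\infty$ such that no open ball of radius $R$ contains more than $P(R,r)$ points at mutual distances greater than $r$.
\end{defn}

Such spaces are proper. They include all proper $\cat$ spaces with cocompact isometry group, and all Hadamard manifolds with curvature bounded below.

\begin{mainthm}\label{thmA}
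Let $G$ be a nontrivial group with trivial amenable radical, acting properly on a $\cat$ space $X$ of bounded geometry. Suppose that $G$ fixes no point of $\del X$, which is automatic if the action is cocompact. Then $\del X$ contains a topologically free $G$-boundary $\Lambda$.
\end{mainthm}

If there is a rank-one element, then $\Lambda=\Lambda G$. In that case the argument needs no bounded geometry, and it shows that cocompactness and geodesic completeness can be deleted from \cite[Theorem A]{MWY}; see Corollary \ref{cor:rankone}.

\subsection{Applications to \texorpdfstring{$C^\ast$}{C*}-algebras}
Our main result solves the problem above for discrete isometry groups in bounded geometry. An action is \emph{uniformly proper} if $\sup_{x}\#\{g:d(x,gx)<r\}<\infty$ for every $r$.

\begin{mainthm}\label{thmB}
Let a nontrivial group $G$ act properly on a $\cat$ space $X$ of bounded geometry. The following are equivalent.
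\begin{enumerate}[label=(\roman*)]
\item $G$ is $C^\ast$-simple.
\item $G$ is completely $C^\ast$-selfless.
\end{enumerate}
If $G$ fixes no point of $\del X$, or if the action is uniformly proper, they are also equivalent to:
\begin{enumerate}[label=(\roman*),start=3]
\item $G$ has trivial amenable radical.
\end{enumerate}
\end{mainthm}

A \emph{$\cat$ group} is one acting properly and cocompactly on a proper $\cat$ space. Such an action is uniformly proper, and so is its restriction to any subgroup.

\begin{maincor}\label{corC}
A nontrivial subgroup $G$ of a $\cat$ group is completely $C^\ast$-selfless if and only if its amenable radical is trivial. In that case $C_r^\ast(G)$ has strict comparison and stable rank one.
\end{maincor}

\begin{mainthm}\label{thmD}
In Theorem \ref{thmA}, one can choose $\Lambda$ so that $C(\Lambda)\rtimes_rG$ is simple and purely infinite.
\end{mainthm}

Let us compare with earlier work. For groups with trivial amenable radical, selflessness is known in the acylindrically hyperbolic case \cite{AGKP,Oz,Ya} and in the linear case \cite{Vi}. Amrutam, Chen and Wasilewski \cite{ACW} proved it for finitely generated groups with rapid decay. To our knowledge rapid decay is not known for all $\cat$ groups, and it fails for some of the groups in Theorem \ref{thmB}. The closest geometric results are those of Le Bars, Leibtag and Vigdorovich \cite{LLV} on exotic buildings, and of Amrutam, Banerjee and Gulbrandsen \cite{ABG} on finite-dimensional cube complexes, which they do not require to be locally finite. We use no cell structure, and we do not use the recent rank rigidity theorem \cite{CLS} for geometric actions on geodesically complete spaces.

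\begin{rmk}
Condition (iii) does not imply (i) on arbitrary proper $\cat$ spaces. Consider the group of automorphisms of the planar trivalent tree that preserve the cyclic order of the edges at all but finitely many vertices. It has trivial amenable radical and is not $C^\ast$-simple \cite[Theorem C]{LB}. It lies in Thompson's group $V$, which acts properly on a locally finite $\cat$ cube complex \cite{Fa}.

We leave open whether, in bounded geometry, (iii) implies (i) for actions that fix a point at infinity and are not uniformly proper.
\end{rmk}

We now describe the proofs. The set $\Lambda$ consists of the directions of steepest descent of a family of convex functions. We do not know that any element of $G$ contracts an open subset of $\Lambda$, so ping-pong is not available. Instead we show that some random walk has positive drift with respect to \emph{every} Busemann function centred in $\Lambda$. We then take $n^3$ independent samples of the walk at time $n$. By bounded geometry these samples distinguish only $e^{O(n^2)}$ points of $\Lambda$, so large deviation estimates hold at all points simultaneously. This is enough to construct the isometry required by a criterion of Ozawa.

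\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects facts on convex functions and boundaries. Section \ref{sec:bdry} constructs $\Lambda$ and proves Theorem \ref{thmA}. Section \ref{sec:walk} contains the probabilistic argument. Theorems \ref{thmB} and \ref{thmD} are proved in Section \ref{sec:cstar}.

\section{Preliminaries}\label{sec:prelim}
Groups are countable, and actions on metric spaces are isometric. Our reference for $\cat$ geometry is \cite{BH}. In this section $X$ is an unbounded proper $\cat$ space with base point $o$.

\subsection{Convex functions and the visual boundary}
We give $\del X$ the cone topology and write $\angle$ for the angle metric. Let $\gamma_{x,z}$ be the ray from $x$ to $z\in\del X$, and let $b_z$ be the Busemann function of $z$ with $b_z(o)=0$. For an isometry $g$,
\begin{equation}\label{eq:cocycle}
b_z(gx)=b_z(go)+b_{g^{-1}z}(x),\qquad b_{gz}(go)=-b_z(g^{-1}o).
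\end{equation}
By convexity and the first variation formula,
\begin{equation}\label{eq:var}
b_z(y)-b_z(x)\ge -d(x,y)\cos\angle_x(y,z),
\end{equation}
with equality if and only if $b_z$ is affine on $[x,y]$.

Let $\CF$ be the set of convex $1$-Lipschitz functions vanishing at $o$. It is convex, and compact under locally uniform convergence. Isometries act on it affinely by $(gf)(x)=f(g^{-1}x)-f(g^{-1}o)$, and $gb_z=b_{gz}$. Define
\[
\sigma(f,\eta)=\lim_{t\to\infty}\frac{f(\gamma_{x,\eta}(t))}{t}=\sup_{t>0}\frac{f(\gamma_{o,\eta}(t))}{t},\qquad s(f)=\min_{\eta\in\del X}\sigma(f,\eta).
\]
Both functions are lower semicontinuous and invariant under isometries. We have $\sigma(f,\eta)\le0$ exactly when $f$ is non-increasing on all rays to $\eta$. Also
\[
\sigma(b_z,\eta)=-\cos\angle(z,\eta);
\]
see \cite[\S3.1]{KLM}. If $f_n\to f$ in $\CF$ and $y_n\to\eta\in\del X$, convexity along $[o,y_n]$ gives
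\begin{equation}\label{eq:lsc}
\sigma(f,\eta)\le\liminf_n f_n(y_n)/d(o,y_n).
\end{equation}

The following lemma is well known.

\begin{lem}\label{lem:steep}
If $s(f)<0$, then $\sigma(f,\cdot)$ has a unique minimizer $\xi(f)$.
\end{lem}
\begin{proof}
Given two minimizers $\eta\neq\eta'$, let $y_t$ be the midpoint of $\gamma_{o,\eta}(t)$ and $\gamma_{o,\eta'}(t)$. Then $f(y_t)\le s(f)t$, so $y_t$ goes to infinity. The rays diverge linearly, so $d(o,y_t)\le\theta t$ for some $\theta\in(0,1)$ and all large $t$. Now \eqref{eq:lsc} gives $s(f)\le s(f)/\theta$, which is false.
\end{proof}

For $\Delta\subset\del X$ we use the closed set
\[
\Delta^\perp=\{\zeta\in\del X:\angle(\zeta,z)\le\pi/2\text{ for all }z\in\Delta\}.
\]
We say that a nonempty $\Delta$ \emph{spans} $X$ if $X$ is the only closed convex subset whose boundary contains $\Delta$. In that case a continuous convex function that is non-increasing on all rays to points of $\Delta$ is constant, as one sees from its sublevel sets. In particular $\Delta^\perp=\emptyset$.

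\begin{lem}\label{lem:escape}
Let $p_n$ be the projection of $o$ to a closed convex set $C_n$, and let $z_n\in\del C_n$. If $p_n\to\zeta\in\del X$ and $z_n\to z$, then $\angle(z,\zeta)\le\pi/2$.
\end{lem}
\begin{proof}
Every point of $C_n$ is at least as close to $p_n$ as to $o$, so $b_{z_n}(p_n)\le0$. Apply \eqref{eq:lsc}.
\end{proof}

\subsection{Bounded geometry}
Suppose that $X$ has bounded geometry, and put $Q=P(3,1/2)$. A closed ball of radius $2$ is covered by $Q$ closed balls of radius $1/2$. By induction, a closed ball of integer radius $R\ge1$ is covered by $Q^R$ of them. Note also that an isometrically embedded product of rays has at most $Q$ factors.

The next lemma is a variant of results in \cite{FNS,BL}. We give a direct proof.

\begin{lem}\label{lem:fix}
If $G$ preserves a nonempty set $B\subset\del X$ with $B\subset B^\perp$, then $G$ fixes a point of $\del X$.
\end{lem}
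\begin{proof}
Given $x\in X$, choose $z_1,\dots,z_q\in B$ with $q\le Q$ so that each $\gamma_{x,z}(1)$, $z\in B$, is within $1/2$ of some $\gamma_{x,z_i}(1)$. Put $h=1/(10Q)$, $x_0=x$ and $x_i=\gamma_{x_{i-1},z_i}(h)$. Then $d(x,x_i)\le1/10$, and no $b_z$ with $z\in B$ increases at any step.

For $z\in B$ and the corresponding $i$, the points $\gamma_{x_{i-1},z}(1)$ and $\gamma_{x_{i-1},z_i}(1)$ are within $7/10$ of each other. By convexity, $b_z(x_i)\le b_z(x_{i-1})-3h/10$. So $f=\sup_{z\in B}b_z$ satisfies $f(x_q)\le f(x)-3h/10$. Iterating and using \eqref{eq:lsc}, we get $s(f)<0$. By \eqref{eq:cocycle}, $gf-f$ is bounded for each $g\in G$. Hence $G$ fixes $\xi(f)$.
\end{proof}

\begin{lem}\label{lem:net}
Let $\Lambda\subset\del X$ and let $R\ge1$ be an integer. There is $\Lambda_R\subset\Lambda$ with $|\Lambda_R|\le Q^R$ such that for every $z\in\Lambda$ some $z'\in\Lambda_R$ satisfies
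\[
|b_z(x)-b_{z'}(x)|\le1+d(o,x)^2/(2R)\qquad\text{for all }x\in X.
\]
\end{lem}
\begin{proof}
Choose $\Lambda_R$ so that each $\gamma_{o,z}(R)$ is within $1$ of some $\gamma_{o,z'}(R)$. For $\gamma=\gamma_{o,z}$ and $t>R$, the $\cat$ inequality gives
\[
d(x,\gamma(R))^2\le(1-R/t)\,d(x,o)^2+(R/t)\,d(x,\gamma(t))^2-R(t-R).
\]
As $t\to\infty$ the right side tends to $d(x,o)^2+2Rb_z(x)+R^2$. Therefore
\[
0\le d(x,\gamma(R))-R-b_z(x)\le d(o,x)^2/(2R).
\]
Apply this to $z$ and to $z'$.
\end{proof}

\subsection{Topological dynamical systems}\label{ss:dyn}
We use the following facts from \cite[Chapter III]{Gl}. A continuous equivariant image of a $G$-boundary is a $G$-boundary, and so is a minimal subset of a finite product of $G$-boundaries. Suppose that $G$ acts affinely on a compact convex set $\CK$ with no smaller nonempty compact convex invariant subset. Then the closure of the extreme points of $\CK$ is a $G$-boundary, and it lies in every nonempty closed invariant subset of $\CK$.

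Let $\Lambda$ be a metrizable $G$-boundary, $m$ a probability measure on $\Lambda$, and $U$ a nonempty open set. The orbit closure of $m$ contains every Dirac mass, so there are $g_n\in G$ with $m(g_nU)\to1$. If $m$ has full support, every point of $\Lambda$ is then a limit of points $z_n\in g_nU$. We write $G_{(U)}$ for the pointwise stabilizer of $U$.

\section{Actions on visual boundaries in arbitrary rank}\label{sec:bdry}
We first construct $\Lambda$ for a special class of actions. We then reduce to that class and prove topological freeness. Recall that a Clifford translation is an isometry with constant displacement function.

\begin{defn}
An action $G\curvearrowright Y$ on a $\cat$ space of bounded geometry is \emph{taut} if $Y$ is not a point, $Y$ has no nontrivial Clifford translation, $G$ fixes no point of $\del Y$, and $G$ preserves no nonempty closed convex subset other than $Y$.
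\end{defn}

A taut action has unbounded orbits. If $Y=Y_1\times Y_2$ and $G$ acts diagonally, then the action on each factor is taut unless that factor is a point.

\subsection{Construction of the boundary}
The second half of the following proof is a splitting argument used by Caprace and Monod \cite[\S3]{CM}.

\begin{lem}\label{lem:split}
Let $G\curvearrowright Y$ be taut, and let $\Delta\subset\del Y$ be nonempty and invariant. Then $Y=Y_1\times Y_2$, where $G$ acts diagonally and $\Delta\subset\del Y_1$ spans $Y_1$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:fix}, $\Delta^\perp\cap\Delta^{\perp\perp}=\emptyset$. By compactness there is a finite set $B\subset\Delta^\perp$ with $\Delta^\perp\cap B^\perp=\emptyset$. The set $C_0=\{x:b_\zeta(x)\le0\text{ for all }\zeta\in B\}$ has boundary $B^\perp\supset\Delta$.

Let $\mathcal C$ be the family of closed convex sets whose boundary contains $\Delta$. The members of $\mathcal C$ inside $C_0$ all meet one fixed ball, since otherwise Lemma \ref{lem:escape} gives a point of $\Delta^\perp\cap B^\perp$. So a chain of them has nonempty intersection, which again belongs to $\mathcal C$. Hence $\mathcal C$ has minimal members.

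Let $C,C'$ be minimal members. The function $d(\cdot,C')$ is non-increasing on rays to $\Delta$, so it is constant on $C$. Likewise $d(\cdot,C)$ is constant on $C'$. By the sandwich lemma \cite[II.2.12]{BH}, the convex hull of $C\cup C'$ is $C\times[0,d(C,C')]$. Each slice is again a minimal member.

For three minimal members, the composite of the projections $C\to C'\to C''\to C$ is an isometry of $C$ with bounded, hence constant, displacement. If it were nontrivial, it would translate a line. This is impossible, because the composite of the projections around three parallel lines is the identity \cite[II.2.15]{BH}.

It follows that the union of the minimal members is convex and is a metric product, with these members as slices. The union is invariant, hence dense, and completing gives $Y=C\times Y_2$. Since $G$ permutes the slices, it acts diagonally \cite[I.5.3]{BH}.
\end{proof}

\begin{prop}\label{prop:bdry}
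If $G\curvearrowright Y$ is taut, then $\del Y$ contains a $G$-boundary that spans $Y$.
\end{prop}
\begin{proof}
\textbf{Case 1:} The action is not a diagonal action on a product of two unbounded spaces. By Lemma \ref{lem:split}, every nonempty invariant subset of $\del Y$ spans $Y$. So it suffices to find any $G$-boundary in $\del Y$.

The functions $\int b_z\,dm(z)$, with $m$ a probability measure on $\del Y$, form a compact convex invariant subset of $\CF$. Let $\CK$ be a minimal nonempty compact convex invariant subset of it. We claim that $s$ takes a negative value on $\CK$. Suppose instead that $s\ge0$ on $\CK$.

If $s(f)>0$ for some $f\in\CK$, take $g_n$ with $d(o,g_no)\to\infty$. By \eqref{eq:lsc}, $\liminf f(g_no)/d(o,g_no)>0$. Since $(g_n^{-1}f)(g_n^{-1}o)=-f(g_no)$, \eqref{eq:lsc} shows that $s<0$ at any limit point of $g_n^{-1}f$. This is excluded, so $s=0$ on $\CK$.

Let $(f_i)_{i\ge1}$ be dense in $\CK$, and choose $\eta$ with $\sigma(\sum2^{-i}f_i,\eta)=0$. Each $\sigma(f_i,\eta)$ is nonnegative, so each is zero. By semicontinuity, $\sigma(f,\eta)\le0$ for all $f\in\CK$. The set of $\eta$ with this last property is nonempty and invariant, so it spans $Y$. Hence $\CK=\{0\}$.

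Thus an average of Busemann functions is constant, and so some $b_z$ is affine on all geodesics. By \eqref{eq:var}, $\angle_x(y,z)+\angle_y(x,z)=\pi$ for all $x\ne y$. The convex hull of $\gamma_{x,z}\cup\gamma_{y,z}$ is therefore flat \cite[II.9.3]{BH}. So $x\mapsto\gamma_{x,z}(1)$ is an isometric embedding that moves every point by $1$. Its image is closed and convex with boundary $\del Y$, hence equals $Y$. We have found a nontrivial Clifford translation, and this contradiction proves the claim.

Let $s_0=\min_{\CK}s<0$, and let $Z$ be the closure of the extreme points of $\CK$. The set $\{f\in\CK:s(f)=s_0\}$ is closed and invariant, so it contains $Z$. The equivariant map $\xi:Z\to\del Y$ of Lemma \ref{lem:steep} has the closed graph $\{(f,\eta):\sigma(f,\eta)\le s_0\}$, so it is continuous. Hence $\xi(Z)$ is a $G$-boundary.

\textbf{Case 2:} In general, write $Y=Y_1\times\dots\times Y_p$ with a diagonal action, unbounded factors and $p\le Q$ maximal. Case 1 gives spanning boundaries $\Lambda_j\subset\del Y_j$. A minimal subset $\Lambda\subset\prod\Lambda_j$ is a $G$-boundary, and it maps onto each $\Lambda_j$. We embed it in the join $\del Y$ by giving all factors equal weight.

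For $\zeta_j\in\del Y_j$, the closed set $\{z\in\Lambda:\angle(z_j,\zeta_j)\le\pi/2\}$ has empty interior in $\Lambda$. Indeed, if it contained a nonempty open $U$, choose $g_n$ as in \S\ref{ss:dyn} for a measure of full support. A limit point of $g_n\zeta_j$ in $\del Y_j$ would then lie in $\Lambda_j^\perp=\emptyset$.

Given $\zeta\in\del Y$ with components $\zeta_j$, some $z\in\Lambda$ therefore has $\angle(z_j,\zeta_j)>\pi/2$ for all components at once. Then $\angle(z,\zeta)>\pi/2$. So $\Lambda^\perp=\emptyset$ in $\del Y$. In the splitting that Lemma \ref{lem:split} gives for $\Lambda$, the boundary of the second factor lies in $\Lambda^\perp$. That factor is thus a point, and $\Lambda$ spans $Y$.
\end{proof}

\subsection{Reduction to taut actions}
Say that $G\curvearrowright X$ has \emph{property} (M) if there is $\eps_0>0$ such that the group $\langle g\in G:d(x,gx)<\eps_0\rangle$ is amenable for every $x\in X$. Every proper action on a $\cat$ space of bounded geometry has (M). Indeed, for a suitable $\eps_0$ these groups are virtually nilpotent, by the generalized Margulis lemma of Breuillard, Green and Tao \cite[Corollary 11.17]{BGT}.

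The following reduction is in the spirit of Adams and Ballmann \cite{AB}.

\begin{lem}\label{lem:reduce}
Let $G\curvearrowright X$ have \textup{(M)}, where $X$ has bounded geometry. Then there is a diagonal action $G\curvearrowright\R^k\times Y$ with \textup{(M)} such that $Y$ is a point or $G\curvearrowright Y$ is taut. If the action on $X$ is uniformly proper, the new action can be chosen uniformly proper. If $G$ fixes no point of $\del X$, then $\R^k\times Y$ can be chosen to be a closed convex invariant subset of $X$.
\end{lem}
\begin{proof}
Suppose first that $G$ fixes no point of $\del X$. The projection $p$ of $o$ to a closed convex invariant set satisfies $d(p,gp)\le d(o,go)$ for all $g$. These projections are bounded, since an accumulation point in $\del X$ would be fixed. So there is a minimal nonempty closed convex invariant set. By \cite[II.6.15]{BH} it splits equivariantly as $\R^k\times Y$, where $Y$ has no nontrivial Clifford translation. This space is as required.

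In general, consider all actions of $G$ on complete $\cat$ spaces with the same bounds $P(R,r)$ and the same $\eps_0$. In the uniformly proper case, require also the same bounds on $\#\{g:d(x,gx)<r\}$. A failure of any of these conditions is witnessed by finitely many strict inequalities between distances. So the class is closed under pointed ultralimits along which each $g$ has bounded displacement. It is also closed under passing to closed convex invariant subsets. Choose in it a diagonal action on $\R^k\times X'$ with $k\le Q$ maximal.

Suppose that $G$ fixes the endpoint of a ray $\gamma$ in $X'$. Then $G$ acts on an ultralimit of $(X',\gamma(n))$, and it maps the line $t\mapsto(\gamma(n+t))_n$ to parallel lines. The parallel set of this line is invariant and splits equivariantly as $\R\times X''$ \cite[II.2.14]{BH}. This contradicts the maximality of $k$. So the first paragraph applies to $X'$.
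\end{proof}

\begin{lem}\label{lem:amen}
Let a diagonal action $G\curvearrowright\R^k\times Y$ have \textup{(M)}. If $S\subset G$ is finite and $\inf_{y\in Y}\max_{g\in S}d(y,gy)=0$, then $H=\langle S\rangle$ is amenable.
\end{lem}
\begin{proof}
We may assume that $S$ is symmetric. Let $\nu$ be the uniform measure on $S$. Given $n$, choose $y$ moved less than $\eps_0/2$ by all elements of $S^{2n}$. Let $A\le H$ be the amenable group generated by the elements of $H$ that move $(0,y)$ less than $\eps_0$.

The set $S^n\cdot0\subset\R^k$ is covered by $O(n^k)$ sets of diameter less than $\eps_0/2$. So $S^n$ meets only $O(n^k)$ left cosets of $A$. Since $\lambda_{H/A}$ is weakly contained in $\lambda_H$,
\[
\|\lambda_H(\nu)\|^n\ge\|\lambda_{H/A}(\nu)^n\delta_A\|_2\ge c\,n^{-k/2},
\]
with $c>0$ independent of $n$. Thus $\|\lambda_H(\nu)\|=1$, and $H$ is amenable by Kesten's criterion.
\end{proof}

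In particular, the space $Y$ in Lemma \ref{lem:reduce} is not a point unless $G$ is amenable.

\subsection{Topological freeness}
We write $|a|$ for the translation length of an isometry $a$.

\begin{lem}\label{lem:displ}
Let $G$ act on a proper $\cat$ space $X$, and let $\Lambda\subset\del X$ be a $G$-boundary with $\Lambda^\perp=\emptyset$. Let $m$ be a probability measure with support $\Lambda$.
\begin{enumerate}[label=(\roman*)]
\item There are $\delta\in(0,1)$ and $R>0$ such that $d(o,ao)\le R+|a|$ for every isometry $a$ whose fixed set in $\Lambda$ has measure greater than $1-\delta$.
\item Let $U\subset\Lambda$ be open, with $m(g_nU)\to1$, and let $a\in G_{(U)}$. Then $(g_nag_n^{-1})$ is relatively compact in $\operatorname{Isom}(X)$, and its limit points fix $\Lambda$ pointwise.
\end{enumerate}
\end{lem}
\begin{proof}
If $C_n$ are closed convex sets with $m(\del C_n)\to1$, then every $z\in\Lambda$ is a limit of points $z_n\in\del C_n$. Since $\Lambda^\perp=\emptyset$, Lemma \ref{lem:escape} shows that $d(o,C_n)$ is bounded. So there are $\delta,R'$ such that $m(\del C)>1-\delta$ implies $d(o,C)\le R'$. Apply this to $C=\{x:d(x,ax)\le|a|+1\}$, whose boundary contains every fixed point of $a$. This gives (i) with $R=2R'+1$.

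Relative compactness in (ii) follows from (i). A limit point fixes all limits of sequences $z_n\in g_nU$, hence all of $\Lambda$.
\end{proof}

\begin{cor}\label{cor:rankone}
Let a non-elementary group $G$ act properly on a proper $\cat$ space $X$ with a rank-one element. If the action on $\Lambda G$ is faithful, then it is a topologically free strong boundary action.
\end{cor}
\begin{proof}
The limit set is a strong boundary, and it lies in every nonempty closed invariant subset of $\del X$ \cite[\S2.3 and Proposition 3.1]{MWY}. It contains two points at angle $\pi$, so it does not lie in $(\Lambda G)^\perp$. Hence $(\Lambda G)^\perp=\emptyset$. Let $a$ fix a nonempty open subset of $\Lambda G$ pointwise. By properness, the sequence in Lemma \ref{lem:displ}(ii) has a constant subsequence. So a conjugate of $a$ fixes $\Lambda G$ pointwise, and $a=e$.
\end{proof}

\begin{thm}\label{thm:free}
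Let a diagonal action $G\curvearrowright\R^k\times Y$ have \textup{(M)}, with $G\curvearrowright Y$ taut. Let $\Lambda\subset\del Y$ be a $G$-boundary spanning $Y$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item $G$ is $C^\ast$-simple; or
\item $G$ has trivial amenable radical and acts properly on $\R^k\times Y$.
\end{enumerate}
Then $G\curvearrowright\Lambda$ is topologically free.
\end{thm}
\begin{proof}
An isometry of $Y$ fixing $\Lambda$ pointwise has constant displacement, because $\Lambda$ spans $Y$. It is therefore trivial. So in Lemma \ref{lem:displ}(ii), $g_nag_n^{-1}$ converges to the identity of $Y$ for every $a\in G_{(U)}$. Hence for every nonempty open $U$, the elements of $G_{(U)}$ have translation length $0$ on $Y$, and $G_{(U)}$ is amenable by Lemma \ref{lem:amen}.

Suppose that the action is not topologically free. By Baire's theorem, there are a nonempty open $U$ and $a\in G_{(U)}\setminus\{e\}$.

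\textbf{Case (i).} For $z\in\Lambda$, let $G_z^0$ be the directed union of the groups $G_{(V)}$ over the open sets $V\ni z$. It is amenable. Finitely many translates $h_jU$ cover $\Lambda$, so every conjugate $G^0_{gz}$ of $G_z^0$ contains one of the elements $h_jah_j^{-1}$. By Kennedy's theorem \cite[Theorem 1.1]{Ke}, a $C^\ast$-simple group has no amenable subgroup all of whose conjugates meet a fixed finite subset of $G\setminus\{e\}$. This is a contradiction.

\textbf{Case (ii).} The amenable normal subgroup $G_{(\Lambda)}$ is trivial, so $a$ moves some $v\in\Lambda$. Take $m,\delta,R$ as in Lemma \ref{lem:displ}. We construct open sets $\Lambda=W_0\supset W_1\supset\cdots$ with $m(W_{n-1}\setminus W_n)<2^{-n}\delta$; in particular they are nonempty.

Given $W_{n-1}$, choose $h_1,\dots,h_q$ such that the sets $h_j^{-1}W_{n-1}$ cover $\Lambda$. Applying \S\ref{ss:dyn} to the average of the measures $h_j^{-1}m$, we find $g$ with $m(h_jgU)>1-2^{-n}\delta$ for all $j$. Choose $j$ with $h_jgv\in W_{n-1}$, and put $g_n=h_jg$ and $W_n=W_{n-1}\cap g_nU$.

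The element $g_nag_n^{-1}$ fixes $W_n$ pointwise and moves $g_nv\in W_{n-1}$. So the groups $G_{(W_n)}$ increase strictly, and their union $A$ is not finitely generated. Since $m(W_n)>1-\delta$, Lemma \ref{lem:displ}(i) shows that each element of $A$ moves $o\in Y$ by at most $R$. Hence $A$ acts properly on $\R^k$. By Bieberbach's theorems $A$ is finitely generated, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose first that the action is cocompact and fixes the endpoint of a ray $\gamma$. Choose $g_n$ with $d(g_no,\gamma(n))$ bounded. For each $a$ in a finite generating set, $g_n^{-1}ag_n$ takes finitely many values. So $g_ng_l^{-1}$ is central and nontrivial for some $n,l$, which contradicts the triviality of the amenable radical.

Now assume only that $G$ fixes no point of $\del X$. Since $G$ is not amenable, Lemmas \ref{lem:reduce} and \ref{lem:amen} give $\R^k\times Y\subset X$ with $G\curvearrowright Y$ taut. Proposition \ref{prop:bdry} gives a $G$-boundary $\Lambda\subset\del Y\subset\del X$ spanning $Y$. It is topologically free by Theorem \ref{thm:free}(ii).
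\end{proof}

\section{Random walks and Busemann functions}\label{sec:walk}
Throughout this section, $G\curvearrowright Y$ is taut and $\Lambda\subset\del Y$ is a $G$-boundary spanning $Y$.

\subsection{Uniformly positive drift}
We take as base point a minimizer of the energy, as in Izeki's work on the rate of escape \cite{Iz}.

\begin{prop}\label{prop:drift}
There is a base point $o\in Y$ with the following property. Every finite subset of $G$ lies in the support of a symmetric, finitely supported probability measure $\mu$ such that
\[
\min_{z\in\Lambda}\sum_g\mu(g)\,b_z(go)>0.
\]
\end{prop}
\begin{proof}
Let $\nu$ be a symmetric probability measure with support $G$ such that $\mathcal E(x)=\sum\nu(g)d(x,gx)^2$ is finite. The function $\mathcal E$ is continuous. Its sublevel sets are bounded, since $G$ fixes no point of $\del Y$. Let $o$ minimize $\mathcal E$.

Put $\Phi(x)=\sum\nu(g)d(x,go)^2$. The quadrilateral inequality in $\cat$ spaces gives
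\[
d(x,gx)^2+d(o,go)^2\le d(x,go)^2+d(o,gx)^2+2d(o,x)^2.
\]
Averaging over $\nu$ and using $\Phi(o)=\mathcal E(o)\le\mathcal E(x)$, we get $\Phi(x)\ge\Phi(o)-d(o,x)^2$. Differentiating along $\gamma_{o,z}$ gives $\sum\nu(g)d(o,go)\cos\angle_o(go,z)\le0$. By \eqref{eq:var},
\[
\varphi(z):=\sum\nu(g)\,b_z(go)\ge0,
\]
and if equality holds then $b_z$ is affine on every segment $[o,go]$.

We claim that $\varphi$ does not vanish identically on $\Lambda$. Suppose that it does, and let $\Lambda G\subset\del Y$ be the limit set. For $z\in\Lambda$ and $\eta\in\Lambda G$, the function $b_z$ is affine on $\gamma_{o,\eta}$. So the $G$-invariant function $\sigma(b_z,\eta)=b_z(\gamma_{o,\eta}(1))$ is \emph{continuous} on $\Lambda\times\Lambda G$.

Given $z,z'\in\Lambda$ and $\eta\in\Lambda G$, there are $g_n$ such that $g_nz$ and $g_nz'$ have a common limit and $g_n\eta$ converges. Hence $\sigma(b_z,\eta)=\sigma(b_{z'},\eta)$. This common value is positive, because $\eta\notin\Lambda^\perp$. By \eqref{eq:lsc} and compactness, $b_z(go)>0$ for all $z\in\Lambda$ as soon as $d(o,go)$ is large. This contradicts $b_{gz}(go)=-b_z(g^{-1}o)$, and the claim follows.

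Since $\Lambda$ is minimal and $\nu$ has full support,
\[
\sum\nu^{\ast2}(g)\,b_z(go)=\varphi(z)+\sum\nu(g)\,\varphi(g^{-1}z)>0\qquad(z\in\Lambda).
\]
The series converge uniformly in $z$. Take for $\mu$ the normalized restriction of $\nu^{\ast2}$ to a large finite symmetric set.
\end{proof}

We use this base point from now on.

\subsection{Random families of isometries}
The next result takes the place of north--south dynamics.

\begin{prop}\label{prop:family}
Let $F\subset G$ be finite and symmetric with $e\in F$. Let $U_+,U_-\subset\Lambda$ be nonempty open sets, and let $0<\eps<1$. There are $L>0$, a nonempty finite set $I=-I\subset\Z\setminus\{0\}$, and elements $t_i\in G$ for $i\in I$, with $t_{-i}=t_i^{-1}$, having the following property. Put
\[
S_i=\{w\in\Lambda:b_w(t_io)\le-L/2\},\qquad U_i=U_{\operatorname{sgn}i}.
\]
Then for all $z\in\Lambda$ and $a\in F$:
\begin{enumerate}[label=(\alph*)]
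\item $\#\{i:b_z(t_io)<L\}\le\eps|I|^{1/2}$;
\item $\#\{(i,j):i\ne\pm j,\ t_iz\in S_i,\ at_iz\in S_j\}\le\eps|I|$;
\item $\#\{i:t_iz\notin U_i\}\le\eps|I|$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose continuous functions $\phi_\pm:\Lambda\to[0,1]$ with maximum $1$, vanishing outside $U_\pm$. For every probability measure $m$ on $\Lambda$ we have $\sup_g\int\phi_\pm(gz)\,dm(z)=1$. By the Hahn--Banach theorem there are finitely supported probability measures $\alpha_\pm$ on $G$ with
\begin{equation}\label{eq:alpha}
\sum_g\alpha_\pm(g)\,\phi_\pm(gz)>1-\eps/8\qquad(z\in\Lambda).
\end{equation}
Let $B$ be the union of their supports. Take $\mu$ from Proposition \ref{prop:drift} with support containing $B^{-1}FB$, and denote the minimum there by $4c$.

Let $n$ be large, and put $N=n^3$ and $L=cn$. All constants below are independent of $n$. For $1\le k\le N$ set
\[
t_k=g_k^+Z_k(g_k^-)^{-1},\qquad t_{-k}=t_k^{-1}=g_k^-Z_k^{-1}(g_k^+)^{-1},
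\]
where $g_k^\pm$ has law $\alpha_\pm$, $Z_k$ has law $\mu^{\ast n}$, and all these variables are independent. Put $I_0=\{\pm1,\dots,\pm N\}$ and $t_0=e$. Fix an integer $D$ such that all $t_i$ and all $a\in F$ move $o$ by at most $Dn$.

For $w\in\Lambda$, \eqref{eq:cocycle} expresses $b_w(Z_ko)$ as a sum of $n$ bounded increments, each of conditional mean at least $4c$. The law of $Z_k^{-1}$ is that of $Z_k$, and the factors $g_k^\pm$ contribute bounded terms. So Azuma's inequality gives $\kappa>0$ such that, for large $n$,
\begin{equation}\label{eq:LD}
\PP\big(b_w(t_jo)<2L\big)\le e^{-\kappa n}\qquad(w\in\Lambda,\ j\in I_0).
\end{equation}

\textbf{Step 1: few exceptional indices.} Define
\[
J(z,a)=\{j\in I_0:b_{at_iz}(t_jo)<L\text{ for some }i\in I_0\cup\{0\}\text{ with }i\ne\pm j\}.
\]
Choose integers $K\ge18D^2/c$ and $M>(K\log Q)/\kappa$. We claim that, with probability tending to $1$,
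\begin{equation}\label{eq:J}
|J(z,a)|<6M\qquad\text{for all }z\in\Lambda,\ a\in F.
\end{equation}

Suppose that $|J(z,a)|\ge6M$. Choose $3M$ members $j$ with distinct absolute values, and a witness $i(j)$ for each. Join $j$ to $j'$ if $|i(j)|=|j'|$. This graph has no loops, and no subgraph has more edges than vertices, so it is $3$-colourable. A largest colour class gives members $j_1,\dots,j_M$ with witnesses $i_1,\dots,i_M$ such that no $|i_r|$ is among $|j_1|,\dots,|j_M|$.

By Lemma \ref{lem:net}, for large $n$ some $z'\in\Lambda_{Kn}$ satisfies $|b_z-b_{z'}|\le L/2$ on the ball of radius $3Dn$ about $o$. Since $b_{gz}(x)=b_z(g^{-1}x)-b_z(g^{-1}o)$, it follows that
\[
b_{at_{i_r}z'}(t_{j_r}o)<2L\qquad(1\le r\le M).
\]
Fix $z'$, $a$ and the indices, and condition on $t_{i_1},\dots,t_{i_M}$. These $M$ events are then independent, and \eqref{eq:LD} applies to each. So \eqref{eq:J} fails with probability at most
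\[
|F|\,Q^{Kn}(2N+1)^{2M}e^{-\kappa Mn},
\]
which tends to $0$.

\textbf{Step 2: most images lie in $U_\pm$.} Distinct Busemann functions have unbounded difference. By compactness there is an integer $\rho$ such that $|\phi_\pm(w)-\phi_\pm(w')|\le\eps/8$ whenever $|b_w-b_{w'}|\le4$ on the ball of radius $\rho$ about $o$. Apply Lemma \ref{lem:net} with $R=(Dn+\rho)^2$. For each $z\in\Lambda$ we get $z'\in\Lambda_R$ with $|b_z-b_{z'}|\le2$ on the ball of radius $Dn+\rho$. Hence $|\phi_\pm(t_iz)-\phi_\pm(t_iz')|\le\eps/8$ for all $i$.

For fixed $z'$ and a fixed sign, \eqref{eq:alpha} and Hoeffding's inequality give
\[
\PP\Big(\frac1N\sum_{k=1}^N\phi_\pm(t_{\pm k}z')<1-\frac\eps4\Big)\le e^{-\eps^2N/32}.
\]
Now $|\Lambda_R|=e^{O(n^2)}$ and $N=n^3$. So with probability tending to $1$, both averages are at least $1-3\eps/8$ at every $z\in\Lambda$. In that case
\begin{equation}\label{eq:U}
\#\{i\in I_0:t_iz\notin U_i\}\le\eps N\qquad\text{for all }z\in\Lambda.
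\end{equation}

\textbf{Step 3: the sets $S_i$ rarely meet.} Say that distinct $k,l\in\{1,\dots,N\}$ \emph{conflict} if $aS_i\cap S_j\ne\emptyset$ for some $a\in F$, $i=\pm k$ and $j=\pm l$. This relation is symmetric. We show that its probability tends to $0$.

By Kingman's subadditive ergodic theorem, $d(o,Z_ko)/n$ converges in probability to a constant $\ell$. Conditionally on $g_k^\pm$ and $g_l^\pm$, the element $t_j^{-1}at_i$ equals $Z'hZ''$ up to bounded factors at the two ends. Here $h\in B^{-1}FB$, and $Z',Z''$ are independent with law $\mu^{\ast n}$. The law of $Z'hZ''$ is at most $\mu(h)^{-1}\mu^{\ast(2n+1)}$. Hence $d(at_io,t_jo)/n\to2\ell$ in probability. The midpoint $p$ of $[at_io,t_jo]$ satisfies
\[
d(o,p)^2\le\tfrac12d(o,at_io)^2+\tfrac12d(o,t_jo)^2-\tfrac14d(at_io,t_jo)^2,
\]
so $d(o,p)/n\to0$ in probability.

On the other hand, if $w\in aS_i\cap S_j$, then convexity gives $b_w(p)\le-L/2+d(o,ao)$. This forces $d(o,p)\ge cn/2-d(o,ao)$. So the probability of a conflict is at most some $q_n>0$ with $q_n\to0$.

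\textbf{Step 4: conclusion.} By Markov's inequality, with probability at least $1/2$ there are at most $2q_nN^2$ ordered conflicting pairs. For large $n$, fix an outcome for which this, \eqref{eq:J} and \eqref{eq:U} all hold. Discard $\pm k$ from $I_0$ whenever $k$ has more than $4q_nN$ conflicts, and call the remaining set $I$. At most $N/2$ values of $k$ are discarded, so $|I|\ge N$.

Property (c) follows from \eqref{eq:U}. The set in (a) lies in $J(z,e)$, with witness $0$, so it has fewer than $6M$ elements. For a pair $(i,j)$ in (b), we have $j\in J(z,a)$, and $|i|$ conflicts with $|j|$. So there are at most $48Mq_nN$ such pairs. As $M$ does not depend on $n$, both (a) and (b) hold for large $n$.
\end{proof}

\section{Applications to \texorpdfstring{$C^\ast$}{C*}-algebras}\label{sec:cstar}
Let $G\curvearrowright Y$ be taut, and let $\Lambda\subset\del Y$ be a \emph{topologically free} $G$-boundary spanning $Y$. Then $\Lambda$ is infinite and minimal, so it has no isolated points.

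Fix $z_0\in\Lambda$. Write $u_g$ for the left regular representation on $\ell^2G$, and let bounded functions on $\Lambda$ act by $f\delta_x=f(xz_0)\delta_x$. The orbit of $z_0$ is dense, so this represents $C(\Lambda)\rtimes_rG$ faithfully. For a finite sum, Schur's test gives
\begin{equation}\label{eq:schur}
\Big\|\sum_ku_{g_k}f_k\Big\|^2\le\Big(\sup_z\sum_k|f_k(z)|\Big)\Big(\sup_z\sum_k|f_k(g_k^{-1}z)|\Big).
\end{equation}
We call the two factors the \emph{column sum} and the \emph{row sum}. Taking adjoints exchanges them.

\subsection{An approximate isometry}
The shape of the operator below comes from \cite{Oz}, where the functions $h_i$ are mutually orthogonal projections. Ours may overlap.

\begin{prop}\label{prop:T}
Let $F\subset G$ be finite and symmetric with $e\in F$. Let $U\subset\Lambda$ be nonempty and open, and let $0<\eps<1$. There is $T\in C(\Lambda)\rtimes_rG$ such that:
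\begin{enumerate}[label=(\roman*)]
\item $T+T^\ast$ is within $\eps$ of $C_r^\ast(G)$;
\item $\|T^\ast\delta_g\|\le\eps$ for all $g\in G$;
\item $\|T^\ast T-1\|\le6\sqrt\eps$, and $\|T^\ast u_aT\|\le6\sqrt\eps$ for $a\in F\setminus\{e\}$;
\item $\|T^\ast fT\|\le6\sqrt\eps$ for every continuous $f:\Lambda\to[0,1]$ vanishing on $U$.
\end{enumerate}
\end{prop}
\begin{proof}
By topological freeness there are nonempty open sets $U_+,U_-\subset U$ such that the $2|F|$ sets $aU_\pm$, $a\in F$, are pairwise disjoint. Apply Proposition \ref{prop:family}. Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,L/2]$ and to $1$ on $[L,\infty)$. Put
\[
h_i(w)=\chi(-b_w(t_io)),\qquad T=|I|^{-1/2}\sum_{i\in I}h_iu_{t_i}.
\]
The function $h_i$ vanishes outside $S_i$. By (a), the row sum of $T$ is at most $\eps$, which gives (ii).

By \eqref{eq:cocycle}, $h_{-i}(t_i^{-1}w)=\chi(b_w(t_io))$. Therefore
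\[
|I|^{-1/2}\sum_iu_{t_i}-(T+T^\ast)=|I|^{-1/2}\sum_ir_iu_{t_i},\qquad r_i(w)=1-\chi(|b_w(t_io)|).
\]
Taking adjoints exchanges the terms $i$ and $-i$ on the right. So the row and column sums agree, and they are at most $\eps$ by (a). Now \eqref{eq:schur} gives (i).

For $a\in F$ we have
\[
T^\ast u_aT=\frac1{|I|}\sum_{i,j}u_{t_j}^\ast h_ju_ah_iu_{t_i}=\frac1{|I|}\sum_{i,j}u_{t_j^{-1}at_i}\,k_{ij},\qquad k_{ij}(z)=h_j(at_iz)\,h_i(t_iz).
\]
We divide the terms into three groups.

The terms with $j\ne\pm i$ have column sum at most $\eps$ by (b). Their adjoints are the corresponding terms for $a^{-1}$, so their row sum is also at most $\eps$. They contribute an operator of norm at most $\eps$.

When $a=e$, the terms with $j=i$ add up to the function $z\mapsto|I|^{-1}\sum_i\chi(b_z(t_{-i}o))^2$. By (a), it is within $\eps$ of $1$.

There remain the terms with $j=\theta i$, where $\theta=\pm1$ and $(a,\theta)\ne(e,1)$. Let $p_i$ be the indicator function of $\Lambda\setminus U_i$. Since $aU_i\cap U_j=\emptyset$,
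\[
u_a=u_ap_i+p_ju_a(1-p_i).
\]
Substitute this and sum over $i$, for a fixed $\theta$. By (c), the first part has column sum at most $\eps$ and row sum at most $1$. The second part has row sum at most $\eps$ and column sum at most $1$. So each $\theta$ contributes at most $2\sqrt\eps$, and (iii) follows.

For (iv), expand $T^\ast fT$ in the same way. The terms with $j\ne i$ satisfy the same bounds as for $T^\ast T$. The terms with $j=i$ add up to a nonnegative function bounded by $|I|^{-1}\sum_if(t_iz)$, which is at most $\eps$ by (c).
\end{proof}

\subsection{Reduced group \texorpdfstring{$C^\ast$}{C*}-algebras}
We use Ozawa's criterion in the following form. Let $\tau$ be the canonical trace.

\begin{thm}[{\cite[Theorem 13]{Oz}; see also \cite[Theorem C]{KP}}]\label{thm:oz}
Let $A=C_r^\ast(G)$ and let $\omega$ be a free ultrafilter on $\mathbb N$. Suppose that $T=(T_n)\in\mathcal B(\ell^2G)^\omega$ is an isometry with $T+T^\ast\in A^\omega$, and that
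\[
T^\ast xT=\tau(x)1\quad\text{and}\quad\lim_{n\to\omega}\|T_n^\ast x\delta_e\|=0\qquad\text{for all }x\in A.
\]
Then $(A,\tau)$ is completely selfless.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmB}]
The implication (ii)$\Rightarrow$(i) follows from \cite[Theorem 3.1]{Ro}, and (i)$\Rightarrow$(iii) holds for all groups.

Assume (i), or assume (iii) together with one of the two additional hypotheses. Then $G$ is not amenable. Lemmas \ref{lem:reduce} and \ref{lem:amen} give an action on $\R^k\times Y$ with (M), such that $G\curvearrowright Y$ is taut. Under either additional hypothesis, the action on $\R^k\times Y$ can be chosen proper. By Proposition \ref{prop:bdry} and Theorem \ref{thm:free}, $\del Y$ contains a topologically free $G$-boundary $\Lambda$ spanning $Y$.

Let $F_n$ be finite symmetric sets containing $e$ and increasing to $G$. Let $T_n$ be given by Proposition \ref{prop:T} for $F_n$, $U=\Lambda$ and $\eps=2^{-n}$. By part (iii) of that proposition, the sequence $(T_n)$ is bounded and defines an isometry $T$. By part (i), $T+T^\ast\in A^\omega$. By parts (ii) and (iii), the remaining hypotheses of Theorem \ref{thm:oz} hold for $x=u_g$. By linearity and continuity they hold for all $x\in A$.
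\end{proof}

\begin{rmk}
The proof of (i)$\Rightarrow$(ii) used properness only through property (M). So it applies to every action with (M) on a $\cat$ space of bounded geometry.
\end{rmk}

\subsection{Reduced crossed products}
\begin{proof}[Proof of Theorem \ref{thmD}]
Take $\Lambda\subset\del Y$ as in the proof of Theorem \ref{thmA}. Since $C(\Lambda)\rtimes_rG\ne\mathbb C$, it suffices to show that for every nonzero positive $x$ there is $y$ with $y^\ast xy$ invertible. The first step is the standard one from \cite{LS}.

Let $E$ be the faithful expectation onto $C(\Lambda)$, and normalize so that $\|E(x)\|=1$. Choose a finite sum $x'=\sum f_gu_g$ within $1/8$ of $x$. Choose a point $v$ with trivial stabilizer and $E(x)(v)>7/8$. Let $f:\Lambda\to[0,1]$ be continuous, equal to $1$ on an open set $U\ni v$, and supported in a sufficiently small neighbourhood of $v$. Then $fx'f=f^2E(x')$, and so $\|fxf-f^2\|\le3/8$.

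Take $T$ from Proposition \ref{prop:T} for $U$ and $F=\{e\}$. By parts (iii) and (iv), the latter applied to $1-f^2$, we have $\|T\|^2\le1+6\sqrt\eps$ and $\|T^\ast f^2T-1\|\le12\sqrt\eps$. For small $\eps$ this gives $\|T^\ast fxfT-1\|<1$. So $y=fT$ is as required.
\end{proof}

\end{document}
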